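\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\proof}{{\noindent \bf Proof. }}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}[section]
\def\F{\mathbb F}

\title{Local color reduction below the quadratic bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Linial's algorithm colors every $n$-vertex graph of maximum degree $\Delta$
with $O(\Delta^2)$ colors in $O(\log^*n)$ rounds of local communication. A
single further round cannot lower the order of magnitude, because the universal
graphs for local colorings have quadratic chromatic number. We show that a
constant number of further rounds can: they bring the number of colors down to
$O(\Delta^2\,2^{-\sqrt{\log\Delta}/5})$. Thus Linial's quadratic bound is not
optimal for its running time. We also show that $O(\Delta^{2-\varepsilon})$
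colors can be reached in $\Delta^{O(\varepsilon^2)}$ further rounds, in place of
the earlier $\Delta^{\varepsilon/2}$. For small $\varepsilon$ this is less than
the lower bound proved by Hefetz, Kuhn, Maus and Steger in a weaker model, so
their bound does not extend to the standard one. The gain comes from a suitably
chosen orientation, in which every vertex takes care of its outneighbors only.
\end{abstract}

\section{Introduction}

A proper coloring of a graph is a {\em local $k$-coloring} if no closed
neighborhood receives more than $k$ colors. The least $k$ for which there is
such a coloring is the local chromatic number, introduced by Erd\H os, F\"uredi,
Hajnal, Komj\'ath, R\"odl and Seress \cite{EFHKRS}. They asked how many colors a
graph may need if it has a local $k$-coloring with $m$ colors. The answer is the
chromatic number of a universal graph $U(m,k)$. Its vertices are the pairs
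$(x,A)$ with $x\in[m]$, $A\subseteq[m]\setminus\{x\}$ and $|A|=k-1$, and $(x,A)$
is adjacent to $(y,B)$ if $x\in B$ and $y\in A$.

In the directed version, due to K\"orner, Pilotto and Simonyi \cite{KPS}, only
the colors of outneighbors are counted. Simonyi, Tardos and Zsb\'an \cite{STZ}
studied what can be gained by passing from a graph to one of its orientations.
They found a graph for which every orientation gains, and proved that for the
fractional parameters the gain is at most a factor of $e$. Here we use
orientations to gain an unbounded factor in the iterated form of the problem of
coloring $U(m,k)$.

A proper coloring of $U(m,\Delta+1)$ is a rule that lets each vertex of a
properly $m$-colored graph of maximum degree $\Delta$ choose a new color after
looking at its neighbors. If the vertices may look to distance $r$, we get the
$r$-round color reduction algorithms of Linial's LOCAL model \cite{Lin}. Linial
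showed that an $n$-vertex graph can be colored with $O(\Delta^2)$ colors in
$O(\log^*n)$ rounds, and that $\Omega(\log^*n)$ rounds are needed even for
cycles. He observed that his method stops at the quadratic bound and asked
whether more time would help.

In one round the quadratic bound cannot be improved. After earlier bounds in
\cite{SV,KW} this was proved by Kuhn \cite{Kuhn09}. Hefetz, Kuhn, Maus and Steger
\cite{HKMS} gave it the form
$$\chi(U(m,\Delta+1))>\Delta^2/4\qquad\mbox{for }m\ge\Delta^2/4+\Delta/2+1.$$

The known algorithms with fewer colors all pay in time. Barenboim and Elkin
\cite{BE} reached $O(\Delta^{1+\varepsilon})$ colors in $O(\log\Delta\log n)$
rounds. A line of work that keeps the optimal dependence on $n$, including
\cite{Bar,FHK,BEG}, recently led Fuchs and Kuhn \cite{FK} to $\Delta+1$ colors in
$O(\sqrt\Delta+\log^*n)$ rounds. In the best trade-off known to us, $T$ rounds
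beyond Linial's algorithm save a factor of order $T^2$, see Maus \cite{Maus}. As
a step towards a matching lower bound, the authors of \cite{HKMS} proved that
$O(\Delta^{2-\varepsilon})$ colors require $\Omega(\Delta^{\varepsilon/3})$
rounds if a vertex receives its neighbors' messages as a set, without
multiplicities. In this light one would expect that a bounded number of rounds
can save only a bounded factor.

We show that this is false. A fixed number of rounds saves a factor of
$2^{\Omega(\sqrt{\log\Delta})}$, which exceeds every power of $\log\Delta$. To
the best of our knowledge, no constant-round reduction to $o(\Delta^2)$ colors
was known before. The algorithm is deterministic and explicit, and its messages
have $O(\log\Delta)$ bits.

The paper is organized as follows. Section~\ref{const} contains the result for a
constant number of rounds. It is derived from Lemma~\ref{key}, whose proof is
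postponed to Section~\ref{pf}. In Section~\ref{trade} we apply the same lemma to
a growing number of rounds and compare the outcome with the lower bound of
\cite{HKMS}. Logarithms are to base $2$.

We note which of our tools are old. Separating neighbors by evaluating
polynomials goes back to \cite{EFF,Lin}, and its use for separating most
neighbors is due to Kuhn \cite{Kuhn09}. Colorings whose classes have
orientations of small outdegree are the arbdefective colorings of \cite{BE}.
Colors are chosen piece by piece in \cite{Kuhn20}, for example. The new
ingredient is a way of ordering $b^g$ kinds of vertices that takes only $O(b)$
rounds.

\section{Color reduction in a constant number of rounds}\label{const}

Throughout, $G$ is a graph of maximum degree at most $\Delta$, given with a
proper coloring $\ell:V(G)\to[m]$. We call $\ell(v)$ the {\em label} of $v$ and
reserve the word color for the output.

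\begin{defi}{\rm (cf.\ \cite{Lin})}
The $0$-view of a vertex is its label. Its $(r+1)$-view consists of its $r$-view
and the multiset of the $r$-views of its neighbors. The vertices of the
neighborhood graph $N_r(m,\Delta)$ are the $r$-views that occur for some $G$ and
$\ell$. Two of them are adjacent if they occur at adjacent vertices.
\end{defi}

For $m>\Delta$ the graphs $N_1(m,\Delta)$ and $U(m,\Delta+1)$ have homomorphisms
to each other. We describe colorings of $N_r(m,\Delta)$ as algorithms. Every
vertex knows $m$, $\Delta$ and its own label, and in each of $r$ rounds it
announces something to all of its neighbors. Its decisions depend on its label
and on the multiset of the sequences of announcements made by its neighbors so
far. Ties between equally good choices are broken by a fixed rule. The output of
a vertex is then a function of its $r$-view.

\begin{thm}\label{main}
\par\noindent
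(a) For $r=2052$ we have
$$\chi(N_r(\Delta^3,\Delta))=O\left(\Delta^2\,2^{-\sqrt{\log\Delta}/5}\right).$$
The coloring is given by an algorithm with messages of $O(\log\Delta)$ bits.

(b) In the LOCAL model, every $n$-vertex graph of maximum degree at most
$\Delta$ can be properly colored with $O(\Delta^2\,2^{-\sqrt{\log\Delta}/5})$
colors by a deterministic algorithm in $O(\log^*n)$ rounds, using messages of
$O(\log n)$ bits.
\end{thm}

In part (b) the vertices start, as usual, with distinct identifiers of
$O(\log n)$ bits and know $n$ and $\Delta$. We have not tried to optimize the
constants.

The proof has two steps. The first produces a coloring that need not be proper,
together with an orientation in which few arcs leaving a vertex are
monochromatic.

\begin{lem}\label{key}
Let $b\ge4$ be a power of $4$, let $g$ and $D$ be positive integers, and put
$q=b^{g/2}$. Assume that $D\le q$ and $m\le q^D$. There is an algorithm of $2b+4$
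rounds that computes a map $\varphi$ from $V(G)$ to a set of $q^{4g}$ colors and
an orientation of $G$, such that every vertex has at most
$$\beta=\frac{25^gD\Delta}{q^{2g+1}}$$
outneighbors of its own color. At the end every vertex knows the labels of these
outneighbors. The messages have $O(g\log q+\log m)$ bits.
\end{lem}

The square root of the number of colors is $q^{2g}$. The point of the lemma is
the additional factor $q$ in the denominator, which outweighs $25^g$ as soon as
$b>625$. The proof is in Section~\ref{pf}.

The second step is standard. It colors the directed analogue of $U(m,k)$, which
we define as in \cite{STZ}, except that we also allow smaller sets.

\begin{defi}
The vertices of the digraph $U_d(m,k)$ are the pairs $(x,A)$ with $x\in[m]$,
$A\subseteq[m]\setminus\{x\}$ and $|A|\le k-1$. There is an arc from $(x,A)$ to
$(y,B)$ if $y\in A$.
\end{defi}

\begin{lem}\label{linial}{\rm (cf.\ \cite{Lin})}
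Let $\beta\ge1$ be real, $m\ge2$ and $L=\lceil\log m\rceil$. Then
$\chi(U_d(m,\lfloor\beta\rfloor+1))\le4\beta^2L^2$.
\end{lem}

\proof
Take a prime $p$ with $\beta L<p\le2\beta L$. As $p^L\ge m$, there are distinct
polynomials $R_1,\dots,R_m$ over $\F_p$ of degree less than $L$. For a vertex
$(x,A)$, fewer than $p$ elements $z\in\F_p$ satisfy $R_x(z)=R_y(z)$ for some
$y\in A$. Choose any other $z$ and give $(x,A)$ the color $(z,R_x(z))$. A vertex
$(y,B)$ with $y\in A$ cannot have this color, as that would mean
$R_y(z)=R_x(z)$.
\hfill$\Box$

\medskip\par\noindent
{\bf Proof of Theorem~\ref{main}.}
(a) We work with an arbitrary power of four $b\ge1024$ and specialize at the
end. Assume $\Delta\ge b^{3/2}$ and let $m=\Delta^3$. Let $g\ge1$ be the largest
integer for which $q=b^{g/2}$ satisfies $q^{2g+1}\le\Delta$. By maximality,
\begin{equation}\label{size}
\Delta<b^{(g+1)(2g+3)/2}\le b^{5g^2}=q^{10g}.
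\end{equation}
Put $D=30g$. Then $m<q^D$ and $D\le32^g\le q$, so Lemma~\ref{key} applies. The
choice of $g$ gives $\beta\ge1$, and the messages have $O(\log\Delta)$ bits.

Let $A(v)$ be the set of labels of those outneighbors of $v$ that have color
$\varphi(v)$. On every color class of $\varphi$, the map
$v\mapsto(\ell(v),A(v))$ is a homomorphism to $U_d(m,\lfloor\beta\rfloor+1)$.
Each vertex appends to $\varphi(v)$ the color that Lemma~\ref{linial} gives to
its image. This needs no further round. The resulting coloring is proper, and the
number of its colors is at most
\begin{equation}\label{count}
q^{4g}\cdot4\beta^2L^2=4D^2L^2\Delta^2\,\frac{625^g}{q^2}
=4D^2L^2\Delta^2\left(\frac{625}{b}\right)^g,
\end{equation}
where $D$ and $L$ are $O(\log\Delta)$.

Now let $b=1024$, so that there are $2b+4=2052$ rounds. The first inequality of
(\ref{size}) gives $\log\Delta<10(g+2)^2$, that is,
$g>\sqrt{(\log\Delta)/10}-2$. As $\log(1024/625)>0.71$ and
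$0.71/\sqrt{10}>0.22$, the value of (\ref{count}) is
$$O\left(\Delta^2(\log\Delta)^4\,2^{-0.22\sqrt{\log\Delta}}\right)
=O\left(\Delta^2\,2^{-\sqrt{\log\Delta}/5}\right).$$
The finitely many smaller values of $\Delta$ affect only the constant.

\medskip\par\noindent
(b) Linial's algorithm \cite{Lin} computes a proper coloring with $O(\Delta^2)$
colors in $O(\log^*n)$ rounds, and its messages are just the current colors. If
$\Delta$ is below a suitable constant, this is already enough. Otherwise there
are at most $\Delta^3$ colors, and we use them as labels in part (a).
\hfill$\Box$

\medskip\par\noindent
We do not know whether a constant number of rounds can save a fixed power of
$\Delta$.

\section{The trade-off between rounds and colors}\label{trade}

To save a power of $\Delta$ we keep $g$ fixed and let $b$ grow. In this range
Lemma~\ref{key} gives a proper coloring directly.

\begin{thm}\label{poly}
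Let $g$ be a fixed positive integer and $\varepsilon=\frac{2}{2g+1}$. A proper
$\Delta^3$-coloring of a graph of maximum degree at most $\Delta$ can be reduced
to a proper $O(\Delta^{2-\varepsilon})$-coloring in $O(\Delta^{\varepsilon/g})$
rounds. Hence such a coloring can be found in the LOCAL model in
$O(\Delta^{\varepsilon/g}+\log^*n)$ rounds.
\end{thm}

\proof
Put $D=6g+3$. Let $b\ge4$ be the smallest power of $4$ for which $q=b^{g/2}$
satisfies $q\ge D$ and $q^{2g+1}>25^gD\Delta$. Then $q^D>\Delta^3$, so
Lemma~\ref{key} applies. We have $\beta<1$, which means that $\varphi$ is proper.

As $g$ is fixed, $q=O(\Delta^{1/(2g+1)})$. Thus the number of colors is
$q^{4g}=O(\Delta^{2-\varepsilon})$, and the number of rounds is
$2q^{2/g}+4=O(\Delta^{\varepsilon/g})$. The last statement follows by running
Linial's algorithm first.
\hfill$\Box$

\medskip\par\noindent
Note that $\varepsilon/g=(1+o(1))\varepsilon^2$ as $g\to\infty$. The exponent in
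the earlier bound \cite{Maus} is $\varepsilon/2$, so Theorem~\ref{poly} improves
it for every $g\ge3$.

\medskip\par\noindent
{\bf Remark 1.} In the SET-LOCAL model of \cite{HKMS} the multisets in our views
are replaced by sets. Theorem 1.1 of that paper states that, in this model,
reducing at least $2C\Delta^{2-\varepsilon}$ colors to $C\Delta^{2-\varepsilon}$
takes $\Omega(\Delta^{\varepsilon/3})$ rounds, for any constants $C>0$ and
$0<\varepsilon\le1$. Theorem~\ref{poly} with $g\ge4$ shows that the same
statement is false in the LOCAL model. There is no conflict between the two
results, as our algorithm minimizes sums over the neighbors in which
multiplicities count.
\hfill$\diamond$

\medskip\par\noindent
{\bf Remark 2.} The bound (\ref{count}) also covers the range between the two
theorems. For $b\ge1024$ we have $625/b\le b^{-1/15}$, and (\ref{size}) gives
$g\log b\ge\sqrt{(\log\Delta\log b)/5}$. So if $b\ge1024$ is a power of $4$ and
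$\Delta\ge b^{3/2}$, then $2b+4$ rounds reduce $\Delta^3$ colors to
$$O\left(\Delta^2\,2^{-c\sqrt{\log\Delta\log b}}\right)$$
colors, where $c>0$ and the implied constant are absolute.
\hfill$\diamond$

\section{Proof of Lemma \ref{key}}\label{pf}

We first explain the idea. Suppose that a vertex picks one of $q^2$ values and
has to avoid the value of a neighbor. If the neighbor has already chosen, one
value is dangerous. If the two choose at the same time, Linial's method leaves
a dangerous fraction of about $1/q$. This square root is the source of the
quadratic bound.

It would therefore help if the vertices took turns, but turns cost rounds. We
give every vertex a type, which is a string of $g$ digits, and build its color
from $g$ pieces. The $j$th digit decides when the vertex starts to choose the
$j$th piece. Of two neighbors, the one with the lexicographically larger type is
responsible for their edge. It starts later at the first digit where the types
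differ, and this gains it a factor of $q$. At subsequent digits it may well start
earlier. We make this harmless by letting the two vertices choose these pieces on
lines of different slopes.

\subsection{A greedy rule}

The following form of the method of conditional expectations will govern the
choices of a vertex.

\begin{lem}\label{greedy}
A player chooses elements $y_1,\dots,y_s$ of a $q$-element set, one after the
other. A finite set $A$ and numbers $k_{u,i}\ge0$ for $u\in A$ and $i\in[s]$ are
known in advance. Before choosing $y_i$, the player is shown for each $u\in A$ a
set $B_{u,i}$ of size at most $k_{u,i}$. These sets may depend on the earlier
choices in any way. Then the player can ensure that
$$\left|\{u\in A: y_i\in B_{u,i}\mbox{ for all }i\}\right|
\le\sum_{u\in A}\prod_{i=1}^s\frac{k_{u,i}}q.$$
\end{lem}

\proof
Let $A_i$ be the set of those $u\in A$ with $y_j\in B_{u,j}$ for all $j\le i$,
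and let
$$\Phi_i=\sum_{u\in A_i}\prod_{j>i}\frac{k_{u,j}}q.$$
When $y_i$ is to be chosen, $\Phi_i$ is a known function of $y_i$, and its average
over the $q$ choices is at most $\Phi_{i-1}$. The player chooses $y_i$ to minimize
it. Then $|A_s|=\Phi_s\le\Phi_0$.
\hfill$\Box$

\subsection{Types and curves}

As $q$ is a power of $2$, there are fields $\F\subset K$ of orders $q$ and $q^2$.
We have $q^2=b^g$, so we can fix bijections between the three sets $K$, $\F^2$ and
$[b]^g$. We use them without further mention. They need not respect any algebraic
structure.

Since $m\le q^D$, we can assign distinct polynomials over $\F$ of degree less than
$D$ to the labels. Let $P_v$ be the polynomial of the label of $v$. If $u$ and $v$
are adjacent, then $P_u$ and $P_v$ agree at no more than $D-1$ points of $K$.

In the first round the vertices announce their labels. Then each vertex $v$
chooses $z\in\F$ and $\alpha_1,\dots,\alpha_{2g}\in K$ so as to minimize
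$$W_v=\sum_{u\in N(v)}\left(\frac1q+{\bf1}[P_u(z)=P_v(z)]\right)
\prod_{i=1}^{2g}\Bigl(4+q\cdot{\bf1}[P_u(\alpha_i)=P_v(\alpha_i)]\Bigr).$$
For independent uniform choices, the first factor has expectation at most $D/q$.
Each of the other factors has expectation at most $4+q(D-1)/q^2\le5$. Hence the
minimum satisfies
\begin{equation}\label{W}
W_v\le\frac{25^gD\Delta}q.
\end{equation}

The {\em type} of $v$ is the pair $(z,P_v(z))\in\F^2$, read as a string of digits
$$d_1(v)\dots d_g(v)\in[b]^g.$$
For $i\in[2g]$, the $i$th {\em curve} of $v$ is the polynomial
$$f_{v,i}(X)=a_1X+a_2X^2+a_3X^3+a_4X^4\in\F[X],$$
where $(a_1,a_2)$ is $\alpha_i$ and $(a_3,a_4)$ is $P_v(\alpha_i)$. In the second
round the vertices announce their types and curves.

For adjacent vertices $v$ and $u$ put
$$\theta(v,u)=\begin{cases}1&\mbox{if their types are equal,}\\
1/q&\mbox{otherwise,}\end{cases}\qquad
\eta_i(v,u)=\begin{cases}q&\mbox{if }f_{v,i}=f_{u,i},\\
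4&\mbox{otherwise.}\end{cases}$$
Equality of curves means equality of their coefficients. If the types are equal,
then $u$ chose the same $z$ as $v$, and $P_u(z)=P_v(z)$. If $f_{u,i}=f_{v,i}$, then
$u$ chose the same $\alpha_i$ as $v$, and $P_u(\alpha_i)=P_v(\alpha_i)$. So,
whatever the neighbors of $v$ chose, (\ref{W}) gives
\begin{equation}\label{start}
\sum_{u\in N(v)}\theta(v,u)\prod_{i=1}^{2g}\eta_i(v,u)\le\frac{25^gD\Delta}q.
\end{equation}
The curves have degree at most $4$ and no constant term. Thus for every $c\in\F$,
\begin{equation}\label{roots}
\left|\{x\in\F: f_{v,i}(x)-f_{u,i}(x)=c\}\right|\le\eta_i(v,u).
\end{equation}

We orient every edge from the endpoint of lexicographically larger type to the
other one. If the types are equal, we orient it from the larger label to the
smaller.

\subsection{Choosing the color}

For $j\in[g]$ let the $j$th {\em slope} $\lambda_j(v)\in K$ be the element whose
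string of digits is
$$d_1(v)\dots d_{j-1}(v)\,1\dots1.$$
Two vertices have the same $j$th slope if and only if their types agree in the
first $j-1$ digits.

Each vertex $v$ chooses $2g$ {\em parameters} $s_1,\dots,s_g,t_1,\dots,t_g$ in
$K$. Its color $\varphi(v)$ is the sequence of the $g$ points
\begin{equation}\label{point}
\bigl(t_j,\ s_j+\lambda_j(v)\,t_j\bigr)\in K^2,\qquad j=1,\dots,g.
\end{equation}
So $s_j$ selects a line of slope $\lambda_j(v)$, and $t_j$ selects a point on this
line. There are $|K|^{2g}=q^{4g}$ possible colors.

The parameters are chosen in $b+1$ phases. The vertex $v$ chooses $s_j$ in phase
$d_j(v)$, and it chooses all the $t_j$ in phase $b+1$.

Denote the parameters, in the order listed above, also by $w_1,\dots,w_{2g}$. To
choose $w_i$, the vertex first chooses an {\em offset} $c_i\in\F$ and then an
{\em abscissa} $x_i\in\F$, and it sets
$$w_i=\bigl(x_i,\ f_{v,i}(x_i)+c_i\bigr)\in\F^2=K.$$
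A phase takes two rounds. The vertices first choose and announce the offsets of
all their parameters that are due in this phase. Then they choose and announce
the corresponding abscissas.

With the first two rounds, there are $2b+4$ rounds in all. At the end every vertex
knows the colors and labels of its neighbors. The messages have
$O(g\log q+\log m)$ bits. It remains to say how $v$ chooses its $4g$ offsets and
abscissas.

\subsection{Counting the conflicts}

We apply Lemma~\ref{greedy}. The player is $v$, the set $A$ consists of its
outneighbors, and the choices are its offsets and abscissas in chronological
order. Choices made between the same two rounds are taken in the order of their
indices.

Fix an outneighbor $u$. We will show that $\varphi(v)=\varphi(u)$ imposes certain
conditions on the parameters of $v$, at most one on each. They are of two kinds.

\medskip\par\noindent
{\em Forced parameter.} The parameter $w_i(v)$ must equal a value $(x^*,y^*)$
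that $v$ knows before the phase in which it chooses $w_i$. This requires
$c_i(v)=y^*-f_{v,i}(x^*)$ and $x_i(v)=x^*$. For these two choices we take the
corresponding one-element sets in Lemma~\ref{greedy}. They contribute the factor
$1/q^2$ to the product that belongs to $u$.

\medskip\par\noindent
{\em Simultaneous parameter.} We must have $w_i(v)=w_i(u)$, and the two vertices
choose $w_i$ in the same phase. This requires that $x_i(v)$ solve the equation
$$f_{v,i}(x)+c_i(v)=f_{u,i}(x)+c_i(u).$$
Both offsets are known to $v$ when it chooses $x_i$. For this choice we take the
set of solutions, with the bound $\eta_i(v,u)$ from (\ref{roots}). It contributes
the factor $\eta_i(v,u)/q$.

\medskip\par\noindent
For every other choice we take the set $\F$, which contributes the factor $1$.

Let $h$ be the first position in which the types of $v$ and $u$ differ, and let
$h=g+1$ if the types are equal. Suppose that $v$ and $u$ have the same $j$th point
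(\ref{point}). We distinguish three cases.

\medskip\par\noindent
{\em Case $j<h$.} The slopes are equal, so $s_j(v)=s_j(u)$ and $t_j(v)=t_j(u)$. As
$d_j(v)=d_j(u)$, both parameters are simultaneous. Together they contribute
$1/q^2$ times the two corresponding values $\eta_i(v,u)$.

\medskip\par\noindent
{\em Case $j=h$.} The slopes are still equal, so again $s_j(v)=s_j(u)$ and
$t_j(v)=t_j(u)$. The edge is oriented from $v$ to $u$, hence $d_j(v)>d_j(u)$. Thus
$u$ announces $s_j(u)$ before the phase in which $v$ chooses $s_j$, and this
parameter is forced. The parameter $t_j$ is simultaneous. Together they contribute
$1/q^3$ times one value $\eta_i(v,u)$.

\medskip\par\noindent
{\em Case $j>h$.} The slopes differ, so the lines of $v$ and $u$ have exactly one
common point, and we must have
$$t_j(v)=\frac{s_j(u)-s_j(v)}{\lambda_j(v)-\lambda_j(u)}.$$
The right hand side is known to $v$ after phase $b$, no matter which of the two
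lines was chosen first. So $t_j$ is forced and contributes $1/q^2$. We put no
condition on $s_j$.

\medskip\par\noindent
The kinds of the conditions and the bounds on the sizes of the sets depend only on
the types and the curves. So $v$ knows them before the first phase, as
Lemma~\ref{greedy} requires.

Every $j\in[g]$ contributes a factor $1/q^2$. The case $j=h$ occurs exactly when
the types differ, and it contributes a further $1/q$. Each $\eta_i(v,u)$ occurs at
most once, and all of them are at least $1$. Hence the product that belongs to $u$
is at most
$$q^{-2g}\,\theta(v,u)\prod_{i=1}^{2g}\eta_i(v,u).$$

If $\varphi(u)=\varphi(v)$, then every choice of $v$ lies in the set we took for
$u$. Let $v$ follow the rule of Lemma~\ref{greedy}. By (\ref{start}), the number of
its outneighbors of color $\varphi(v)$ is then at most
$$q^{-2g}\cdot\frac{25^gD\Delta}{q}=\beta.$$
This holds whatever the other vertices choose, so it holds for all vertices at once
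when they all follow the rule. The lemma is proved.
\hfill$\Box$

\end{document}
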